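\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Small regions and the least singular value]{Small Regions and Sharp Smoothed Analysis of Symmetric Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $\tilde A=A+E$, where $A$ is an arbitrary real symmetric matrix of size $n$ and $E$ is a Wigner matrix whose entries have exponentially decaying densities of bounded variation (uniform entries, for example). We determine the lower tail of the least singular value of $\tilde A$. Uniformly in $A$ and $0<\eps\le1$,
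\[
\P(\tilde\sigma_n\le\eps/\sqrt n)=(2\varrho_A(0)+o(1))\,\eps+O(\eps^3),
\]
where $\varrho_A\le1/\pi$ is the density of a free convolution. Nothing is assumed about the norm, rank, gaps or eigenvectors of $A$.

This follows from two theorems on regions of the real line. The first gives the expected number of eigenvalues in any region, however small. The second shows that an interval of length $\eps/\sqrt n$ contains $k$ eigenvalues with probability $O(\eps^{k(k+1)/2})$. It also gives the optimal lower bound, of order $1/n$, for the minimum eigenvalue gap.

The proofs shift and dilate the spectrum near a point by changing only a random subset of the entries.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
Fix a real symmetric $n\times n$ matrix $A$, add a random symmetric matrix $E$ with entries of order one, and call the result $\tilde A$. We write $\tilde\lambda_1\ge\dots\ge\tilde\lambda_n$ for its eigenvalues, and set
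\[
\tilde\sigma_n:=\min_i|\tilde\lambda_i|,\qquad \tilde\delta_{\min}:=\min_i(\tilde\lambda_i-\tilde\lambda_{i+1}).
\]
The first quantity governs the conditioning of linear systems, and the second that of eigenvectors. A \emph{region} $D$ is a finite union of intervals. Its length is $|D|$, and $N(D)$ is the number of eigenvalues of $\tilde A$ in it.

Tran and Vu \cite{TV} recently gave conditions under which the noise does not change the number of eigenvalues in a region. They deduced that $\tilde\sigma_n$ is comparable to the least singular value of $A$, provided that the latter exceeds roughly $n^{1/4}$ and the spectrum of $A$ does not cluster near it. We study what the noise does when no such condition is available. This is the question of \emph{smoothed analysis} \cite{SST}. The classical answer is Wegner's estimate.

\begin{theorem}[Wegner \cite{We}]\label{wegner}
If the entries of $E$ on and above the diagonal are independent, with densities bounded by $K$, then $\E N(D)\le Kn|D|$ for every $A$ and $D$.
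\end{theorem}

This gives $\tilde\sigma_n\gtrsim 1/n$, whereas the correct order for $A=0$ is $n^{-1/2}$. For noise from the Gaussian orthogonal ensemble (GOE), Aizenman, Peled, Schenker, Shamis and Sodin \cite{APSSS} replaced $n$ by $O(\sqrt n)$ for every $A$; see also \cite{Bo}. Their proof uses rotation invariance. To our knowledge, the corresponding statement has remained open for non-Gaussian noise, even for entries uniform on an interval; see \cite{FV,APSSS}. We prove it, with the exact constant and with all orders of eigenvalue repulsion.

\begin{theorem}[Informal theorem]
Under continuous noise, no choice of $A$ makes the eigenvalues of $A+E$ approach a given point, or each other, more often than those of the GOE, up to a constant factor.
\end{theorem}

\noindent\textbf{Notation.} Constants $C,c>0$, and the rate in $o(1)$ as $n\to\infty$, may depend on the noise parameter $K$ below and on fixed integers $k,q$. They never depend on $A$, on the region, or on $\eps$. We write $n^{-\infty}$ for a quantity that is $O(n^{-q})$ for every $q$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_\HS$, the entrywise product is $\circ$, and $\ii=\sqrt{-1}$.

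\subsection{The noise and the density}

\begin{definition}[Regular noise]
Let $K\ge2$. A symmetric matrix $E=(\xi_{ab})$ is \emph{$K$-regular} if the $\xi_{ab}$, $a\le b$, are independent, and each has a density $p$ of total variation at most $K$ with $p(t)\le Ke^{-|t|/K}$. It is \emph{normalized} if, in addition, all entries have mean zero and the off-diagonal entries have variance one.
\end{definition}

The entries may have different laws, and the densities may have jumps and disconnected support. All centered log-concave laws with variance of order one are allowed.

Let $\mu_A$ be the empirical spectral distribution of $A/\sqrt n$. For $\im\zeta>0$, let $m_A(\zeta)$ be the unique solution in the upper half-plane of Pastur's equation \cite{Pa}
\begin{equation}\label{pastur}
m=\int\frac{d\mu_A(t)}{t-\zeta-m}.
\end{equation}
Then $\varrho_A(t):=\pi^{-1}\im m_A(t+\ii0)$ is the density of the free convolution of $\mu_A$ with the semicircle law. It satisfies
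\begin{equation}\label{biane}
\varrho_A\le1/\pi,\qquad |\varrho_A(t)-\varrho_A(t')|\le C|t-t'|^{1/3};
\end{equation}
see \cite{Bi} or Appendix \ref{app}. For $A=0$ we have $\varrho_A(0)=1/\pi$.

\subsection{The main theorems}

\begin{theorem}[Regional law]\label{law}
Let $E$ be $K$-regular and normalized. For every symmetric $A$ and every bounded region $D$,
\[
\E N(D)=\sqrt n\int_D\varrho_A(x/\sqrt n)\,dx+o(1)\sqrt n\,|D|.
\]
In particular, $\E N(D)\le(1/\pi+o(1))\sqrt n\,|D|$.
\end{theorem}

The next theorem does not require equal variances.

\begin{theorem}[Repulsion]\label{rep}
Let $E$ be $K$-regular, let $k\ge1$, and put $d:=k(k+1)/2$. For every symmetric $A$ and every interval $I$,
\begin{equation}\label{repA}
\P(N(I)\ge k)\le\E\big[N(I)\one_{N(I)\ge k}\big]\le C(\sqrt n\,|I|)^{d}.
\end{equation}
Moreover, for $k\ge2$ and every $\eps>0$,
\begin{equation}\label{repB}
\E\,\#\{i:\tilde\lambda_i-\tilde\lambda_{i+k-1}\le\eps/\sqrt n\}\le Cn\,\eps^{d-1}.
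\end{equation}
\end{theorem}

\subsection{Moving the spectrum through a mask}
Moving $\tilde A$ in the direction $\phi(\tilde A)$ moves each eigenvalue $\lambda$ with velocity $\phi(\lambda)$. If the law of $\tilde A$ changes slowly under this motion, we can compare a tiny interval with a longer one. For uniform entries, however, the motion immediately pushes mass outside the support.

We therefore use the direction $\Psi\circ\phi(\tilde A)$. The \emph{mask} $\Psi$ has independent bounded entries of mean one, and it vanishes wherever an entry cannot be moved. An eigenvalue does not notice the mask unless its eigenvector has a coordinate larger than a small negative power of $n$. Such eigenvectors do occur for general $A$. But at a given point of the spectrum only a few coordinates can carry them, and for these Wegner's argument is enough.

We make two choices of $\phi$. A logarithmic cutoff shifts the spectrum near a point at negligible cost, and gives Theorem \ref{law}. A function that is linear near the point dilates a cluster of $k$ eigenvalues. Its divergence is essentially at least $k(k+1)/2$, which gives Theorem \ref{rep}.

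Several ingredients are borrowed. Logarithmic cutoffs are familiar from proofs of the Mermin--Wagner theorem \cite{MW}. Integration by parts on a uniform component of a law, and the second moment formula for a divergence, come from Malliavin calculus; see \cite{BC}. The use of minors follows \cite{ESY,NTV}.

\subsection{Structure of the rest of the paper}
\begin{itemize}
\item Section \ref{sec:app} gives the applications, examples on sharpness, and a comparison with earlier work.
\item Section \ref{sec:tools} treats large coordinates and constructs the mask.
\item Sections \ref{sec:shift} and \ref{sec:dil} prove Theorems \ref{law} and \ref{rep}.
\item Section \ref{sec:rem} has concluding remarks. Appendix \ref{app} proves a resolvent estimate used in Section \ref{sec:shift}.
\end{itemize}

\section{New bounds for an arbitrary matrix $A$}\label{sec:app}

\subsection{The least singular value}

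\begin{theorem}\label{lsv}
Let $E$ be $K$-regular. For every symmetric $A$ and $\eps>0$ we have $\P(\tilde\sigma_n\le\eps/\sqrt n)\le C\eps$. If $E$ is normalized, then
\[
\P(\tilde\sigma_n\le\eps/\sqrt n)\le(2/\pi+o(1))\,\eps,
\]
and, for $\eps\le1$,
\[
\P(\tilde\sigma_n\le\eps/\sqrt n)=(2\varrho_A(0)+o(1))\,\eps+O(\eps^3).
\]
\end{theorem}

\begin{proof}
Let $N:=N([-\eps/\sqrt n,\eps/\sqrt n])$. Then $\E N-\E[N\one_{N\ge2}]\le\P(N\ge1)\le\E N$. Apply Theorems \ref{law} and \ref{rep}, together with \eqref{biane}.
\end{proof}

\subsection{Gaps and stability}
Let $\tilde\delta_D$ be the distance between the spectrum of $\tilde A$ and the boundary of $D$. Apply \eqref{repA} with $k=1$ at each boundary point, and \eqref{repB} with $k=2$.

\begin{corollary}\label{gap}
Let $E$ be $K$-regular, and let $D$ have $C_D$ components. For every $A$ and $t>0$,
\[
\P(\tilde\delta_D\le t/\sqrt n)\le C\,C_D\,t,\qquad \P(\tilde\delta_{\min}\le t/n)\le Ct^2.
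\]
\end{corollary}

By Weyl's inequality, with probability at least $1-CC_Dt$, no further perturbation of norm at most $t/\sqrt n$ changes $N(D)$. That perturbation may depend on $E$, as rounding errors do.

\subsection{Band matrices}
Uniformity in $A$ lets us treat noise confined to blocks. The Gaussian case of the next statement, and the reduction in its proof, are due to Peled, Schenker, Shamis and Sodin \cite{PSSS}.

\begin{corollary}
Let $E$ be block diagonal, with independent $K$-regular blocks $E_l$ of sizes $n_l$. Then $\E N(I)\le C|I|\sum_l\sqrt{n_l}$ for every $A$ and $I$.
\end{corollary}

\begin{proof}
By the Schur complement formula, the $l$th diagonal block of $(\tilde A-x-\ii y)^{-1}$ is $(E_l+B-\ii y-\ii Y)^{-1}$, where $B$ and $Y\ge0$ are real symmetric and independent of $E_l$. The function $f(w)=\im\Tr(E_l+B-\ii y-wY)^{-1}$ is bounded and harmonic on $\im w\ge0$. So $f(\ii)$ is an average of the values $f(t)$, $t\in\mathbb R$, and each has expectation at most $C\sqrt{n_l}$ by \eqref{repA}. Sum over $l$ and let $y\to0$.
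\end{proof}

Conditioning on the entries outside the blocks gives $\E N(I)\le Cn|I|/\sqrt W$ for a band matrix of width $W\le n$ with regular entries. In the usual normalization, its density of states is bounded independently of $n$ and $W$.

\subsection{Sharpness}
For small $\eps$, the constant $2/\pi$ is attained at $A=0$, by Theorem \ref{lsv}. The exponent $k(k+1)/2$ is that of the GOE. The order $1/n$ and the quadratic tail in Corollary \ref{gap} also match the GOE \cite{FTW}.

Some continuity of the noise is necessary. Take random signs and $A=\mathrm{diag}(1,L,\dots,L)$. On the event $\xi_{11}=-1$, we have $\tilde\sigma_n\to0$ as $L\to\infty$.

Some condition on the tails is necessary too. Let $A=0$, let the off-diagonal entries be uniform on $[-2,2]$, and let the diagonal entries be uniform on $[0,1/n]\cup[L,L+1-1/n]$. All densities have variation at most $4$. With probability at least $1/e$ exactly one diagonal entry is small, and then $\tilde\sigma_n\le2/n$ for large $L$. Thus Theorem \ref{wegner} cannot be improved under its own assumptions.

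\subsection{Relations to existing results}

\subsubsection{Arbitrary $A$}
For Gaussian noise, \cite{APSSS} proves the probability bound in \eqref{repA} with exponent $k$, and \cite{MV} bounds individual gaps. For non-Gaussian continuous noise, the general bounds we know are Theorem \ref{wegner}, Minami's bound $O((n|I|)^2)$ for two eigenvalues \cite{Mi}, and those of \cite{FV}. Discrete noise and $\|A\|\le n^{O(1)}$ are treated in \cite{Ng,NTV}, with larger polynomial losses. For non-symmetric matrices, the optimal order of the least singular value is due to Sankar, Spielman and Teng \cite{SST} in the Gaussian case, and to Tikhomirov \cite{Ti} for a class of matrices with independent continuous rows.

\subsubsection{The case $A=0$}
Optimal repulsion exponents were obtained for smooth entries in \cite{ESY} and \cite[Appendix B]{BEYY}. Maltsev and Schlein \cite{MS} proved the analogue of Theorem \ref{law} in the bulk, for smooth Hermitian Wigner matrices. For sub-Gaussian entries, which may be discrete, \cite{CJMS} bounds the probability in Theorem \ref{lsv} by $C\eps+e^{-cn}$.

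\subsubsection{Local laws and perturbation bounds}
Local laws for $A+E$, such as \cite{HKR}, restrict $A$ and concern intervals that contain many eigenvalues. The bounds of \cite{TV} complement ours. They show that $\tilde\sigma_n$ is large when the spectrum of $A$ is far from zero and does not cluster, which Theorem \ref{lsv} does not imply.

\section{Large coordinates and the mask}\label{sec:tools}

\subsection{Removing a row}
In the proofs we write $H:=\tilde A$, with eigenpairs $(\mu_i,v_i)$ and resolvent $G(z):=(H-z)^{-1}$. We set
\[
\eta:=n^{-1/2},\qquad T:=\lceil n^{1/200}\rceil,\qquad I_r:=[x-r,x+r],\qquad \eps:=r/\eta.
\]
Unless stated otherwise, $n$ is large. Let $H^{(a)}$ be $H$ without its $a$th row and column. Let $N_a$ be its counting function, $B_a(z)$ its resolvent padded with zeros, and $\E_a$ the expectation given $H^{(a)}$. Let $h_a$ be the $a$th column of $H$, with the diagonal entry replaced by zero.

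By interlacing, for every interval $I$ and $z=x+\ii y$,
\begin{equation}\label{inter}
|N(I)-N_a(I)|\le1,\qquad y^2\,\big|\|G\|_\HS^2-\|B_a\|_\HS^2\big|\le1 .
\end{equation}
Recall that $y\|G\|_\HS^2=\im\Tr G$. With $Q_a:=H_{aa}-z-h_a^\top B_ah_a$, the Schur complement formula gives
\begin{equation}\label{schur}
G_{aa}=1/Q_a,\qquad Ge_a=G_{aa}(e_a-B_ah_a),\qquad -\im Q_a=y(1+\|B_ah_a\|^2).
\end{equation}
Put $\nu_a(I):=\sum_{\mu_i\in I}v_i(a)^2$. With all other entries fixed, Wegner's spectral averaging identity reads
\begin{equation}\label{avg}
\int_{\mathbb R}\nu_a(I)\,d\xi_{aa}=|I|.
\end{equation}
Finally, let $h$ have independent coordinates with densities at most $K$, and let $P$ be an orthogonal projection of rank $j$. By \cite[Theorem 1.1]{RV}, the density of $Ph$ is at most $(CK)^j$. Hence
\begin{equation}\label{rv}
\P(\|Ph\|\le t\sqrt j)\le(Ct)^j .
\end{equation}

\begin{lemma}\label{neg}
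Let $h$ be as above, and let $M$ be real symmetric with $0\le M\le1$ and $\Tr M\ge8q$. Then $\E(h^\top Mh)^{-q}\le C(\Tr M)^{-q}$. The same bound holds for $\lambda_{\min}(X^\top MX)$ if $X$ has two independent columns of this kind.
\end{lemma}

\begin{proof}
The matrix $M$ dominates a convex combination of projections of rank $j=\lfloor\Tr M\rfloor$. By convexity we may take $M$ to be one such projection $P$. The first claim then follows from \eqref{rv}. For the second, $\Tr(X^\top PX)^{-1}$ is the sum of the inverse squared distances from each column of $PX$ to the span of the other. Apply \eqref{rv} with rank $j-1$.
\end{proof}

Define $\Theta(x,y):=\eta\sum_a|G_{aa}(x+\ii y)|$. Note that $N(I_y)\le2(y/\eta)\Theta(x,y)$.

\begin{lemma}\label{meso}
For $y\ge\eta$ and $q\ge1$ there are random variables $\kappa_a\ge0$ with $\E_a\kappa_a\le C$ and $\Theta(x,y)^{2q}\le\frac1n\sum_a\kappa_a$. In particular, $\E N(I_y)^{2q}\le C(y/\eta)^{2q}$.
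\end{lemma}

\begin{proof}
Write $G(t),B_a(t)$ for the resolvents at $x+\ii t$. The functions $f(t)=t^2\|G(t)\|_\HS^2$, $f_a(t)=t^2\|B_a(t)\|_\HS^2$ and $t\|B_a(t)h_a\|$ increase with $t$. Let $t_0$ be the least $t\ge y$ with $f(t)\ge8q+1$, and let $t_a$ be the least $t\ge y$ with $f_a(t)\ge8q$. By \eqref{inter}, $t_a\le t_0$. Considering the cases $t_0=y$ and $t_0>y$ separately, we also get $f(t_0)\le2f_a(t_a)$.

Differentiating in $t$ gives
\[
\sum_a|G_{aa}(y)-G_{aa}(t_0)|\le\int_y^{t_0}\frac{f(t)}{t^2}\,dt\le(8q+1)\sqrt n.
\]
By \eqref{schur}, $|G_{aa}|\le\|Ge_a\|/\|B_ah_a\|$. Cauchy--Schwarz and monotonicity then yield
\[
\Big(\sum_a|G_{aa}(t_0)|\Big)^2\le\sum_a\frac{f(t_0)}{t_0^2\|B_a(t_0)h_a\|^2}\le\sum_a\frac{2f_a(t_a)}{t_a^2\|B_a(t_a)h_a\|^2}.
\]
The number $t_a$ depends only on $H^{(a)}$. So by Lemma \ref{neg}, each of the last summands has a bounded $q$th moment under $\E_a$. Jensen's inequality completes the proof.
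\end{proof}

To prove \eqref{repA} and \eqref{repB} together, we give the symbols $\P^*$ and $\E^*$ two meanings. In the \emph{fixed} case they are $\P$ and $\E$, with a given center $x$. In the \emph{integrated} case we also integrate over $x\in\mathbb R$ against $\eta\,dx$. Since $\eta\int N(I_r)\,dx=2\eps$, Lemma \ref{meso} and \eqref{inter} give, in both cases,
\begin{equation}\label{mom}
\E^*\big[\Theta(x,\eta)^{2q}\one_{N(I_\eta)\ge2}\big]\le\frac Cn\sum_a\P^*(N_a(I_\eta)\ge1)\le C.
\end{equation}
We will prove the following by induction on $k$, for all $n$, $A$, $K$ and $\eps\le1$:
\begin{equation}\label{star}
\P^*(N(I_r)\ge k)\le C\eps^{k(k+1)/2}.
\end{equation}

\subsection{Eigenvectors with a large coordinate}
Let $\mathcal S_k(r)$ be the event that $N(I_r)\ge k$ and $\|v_i\|_\infty\ge1/T$ for some $\mu_i\in I_r$.

\begin{lemma}\label{spiky}
\textup{(a)} For all $r\le1$ we have $\P(\mathcal S_1(r))\le T^{31}r$.

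\textup{(b)} Let $k\ge2$, and assume \eqref{star} for $k-1$. Then $\P^*(\mathcal S_k(r))\le n^{-1/4}\eps^{k(k+1)/2}$ for $n^{-12}\le\eps\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: one row.} Let $\mathcal S_{k,a}$ be the event that $N(I_r)\ge k$ and $|v_i(a)|\ge1/T$ for some $\mu_i\in I_r$. On this event $N_a(I_r)\ge k-1$. An eigenpair $(\mu,u)$ of $H^{(a)}$ satisfies $(H-\mu)u=(h_a^\top u)e_a$. Taking the inner product with $v_i$ shows that $|h_a^\top u|\le2rT$ whenever $\mu\in I_r$.

Also $\nu_a(I_r)\ge T^{-2}$. By \eqref{avg}, this has probability at most $2KT^2r$ over $\xi_{aa}$. Applying \eqref{rv} to $k-1$ eigenvectors of the minor, we obtain
\begin{equation}\label{row}
\E_a\one_{\mathcal S_{k,a}}\le CT^{k+1}r^k\,\one_{N_a(I_r)\ge k-1}.
\end{equation}
For $k\ge3$ we have $nT^{k+1}r^k\le n^{-1/2}T^4\eps^k$, so summing over $a$ proves (b). For $k=1,2$ we must show that few rows contribute.

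\emph{Step 2: the relevant rows.} Take $z=x+\ii$. Let $\mathcal L_a(S)$ be the event that $\im G_{aa}\ge1/S$ and $\im\Tr G\le S$. Then
\begin{equation}\label{few}
\sum_a\one_{\mathcal L_a(S)}\le S^2.
\end{equation}
Write $B=B_a(z)$ and $\bar h=\E h_a$. Given $H^{(a)}$, the following hold with probability $1-n^{-\infty}$ over $h_a$:
\begin{enumerate}
\item[(i)] $\|B\|_\HS\le T^2$ or $\|Bh_a\|^2>2T^2$;
\item[(ii)] $\|B(h_a-\bar h)\|\le T\|B\|_\HS$;
\item[(iii)] $|h_a^\top Bh_a-\E_ah_a^\top Bh_a|\le T(\|B\|_\HS+\|B\bar h\|)$.
\end{enumerate}
The first follows from Lemma \ref{neg}. The others follow from the usual moment bounds for linear and quadratic forms \cite[Lemma B.26]{BS}.

Let $\mathcal M_a$ be the event that $\|B\|_\HS+\|B\bar h\|+|\E_aQ_a|\le T^5$. It depends only on $H^{(a)}$. Suppose that (i)--(iii) hold and $|\xi_{aa}|\le T$.
\begin{itemize}
\item On $\mathcal S_{k,a}$ we have $\im G_{aa}\ge1/(2T^2)$. By \eqref{schur}, both $|Q_a|$ and $\|Bh_a\|^2$ are at most $2T^2$. Now (i)--(iii), in this order, imply $\mathcal M_a$.
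\item On $\mathcal M_a$ we have $|Q_a|\le T^7$ by (iii). Then \eqref{inter} and \eqref{schur} imply $\mathcal L_a(T^{14})$.
\end{itemize}
In particular $\one_{\mathcal M_a}\le2\E_a\one_{\mathcal L_a(T^{14})}$. The conditions (i)--(iii) do not involve $\xi_{aa}$, whose density is $n^{-\infty}$ outside $[-T,T]$. So by \eqref{avg}, the part of $\mathcal S_{k,a}$ on which our suppositions fail has conditional probability $n^{-\infty}r$. Using \eqref{row} on $\mathcal M_a$, we get
\begin{equation}\label{row2}
\P(\mathcal S_{k,a})\le CT^{k+1}r^k\,\P\big(N_a(I_r)\ge k-1,\ \mathcal L_a(T^{14})\big)+n^{-\infty}r\,\P(N_a(I_r)\ge k-1).
\end{equation}
For $k=1$, this and \eqref{few} prove (a).

\emph{Step 3: the case $k=2$.} We claim that
\begin{equation}\label{k2}
\sum_a\P^*\big(N_a(I_r)\ge1,\ \mathcal L_a(T^{14})\big)\le CT^{34}nr.
\end{equation}
Together with \eqref{row2}, this gives $\P^*(\mathcal S_2(r))\le CT^{37}n^{-1/2}\eps^3+n^{-\infty}$, as required.

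In the fixed case, write $N_a(I_r)=\sum_{b\ne a}\nu_b^{(a)}(I_r)$, where $\nu_b^{(a)}$ is defined from $H^{(a)}$. Changing $\xi_{bb}$ by at most $2T$ changes $\|(H-z)w\|$ by a factor of at most $1+2T$, for every vector $w$. It therefore changes the positive matrix $\im G=((H-x)^2+1)^{-1}$ by a factor of at most $T^3$. So if $\mathcal L_a(T^{14})$ holds for one value of $\xi_{bb}\in[-T,T]$, then $\mathcal L_a(T^{17})$ holds for all of them. By \eqref{avg},
\[
\E\big[\nu_b^{(a)}(I_r)\one_{\mathcal L_a(T^{14})}\big]\le Cr\big(\P(\mathcal L_a(T^{17}))+n^{-\infty}\big).
\]
Summing over $a,b$ and using \eqref{few} proves \eqref{k2}.

In the integrated case, fix $H$ and $a$, put $S=T^{14}$, and cut $\mathbb R$ into unit intervals. If one of them contains a center $x$ for which $\mathcal L_a(S)$ holds, then $\im G_{aa}(\cdot+\ii)\ge c/S$ throughout it. Since $\int\im G_{aa}(x+\ii)\,dx=\pi$, there are at most $CS$ such intervals. Each has at most $CS$ eigenvalues of $H^{(a)}$ within distance one. So the centers counted by the $a$th term of \eqref{k2} have measure at most $CS^2r$, which is enough.
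\end{proof}

\subsection{The mask}
A regular density is at least $c$ on some interval of length $c$. Indeed, it has mass at least $3/4$ on some $[-L,L]$ with $L=L(K)$. Cut this into $M$ equal pieces. If the infimum on every piece were below $1/(8L)$, the mass would be at most $1/4+2LK/M$, which is false for large $M$.

Index the entries by $e=(a,b)$, $a\le b$, and write $\partial_e$ for the derivative in $\xi_e$. We generate $\xi_e$ in two stages. With probability $c^2$ it is \emph{active}, and then it is uniform on its interval $[t_e,t_e+c]$. For an active entry set
\[
\psi_e:=6c^{-4}(\xi_e-t_e)(t_e+c-\xi_e),\qquad\zeta_e:=-\partial_e\psi_e.
\]
For the other entries set $\psi_e=\zeta_e=0$. The pairs $(\psi_e,\zeta_e)$ are independent and bounded, with $\psi_e\ge0$, $\E\psi_e=1$ and $\E\zeta_e=0$.

Let $\Psi$ be the symmetric matrix $(\psi_e)$, and let $J$ be the all-ones matrix. Define the symmetric matrix $Z$ by $\Tr(ZV)=\sum_e\zeta_eV_e$ for symmetric $V$. For smooth, compactly supported $\phi$, put $V=\phi(H)$ and
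\[
\mathcal D(\phi):=\Tr(ZV)-\sum_e\psi_e\partial_eV_e,\qquad
\phi_{ij}:=\frac{\phi(\mu_i)-\phi(\mu_j)}{\mu_i-\mu_j},\qquad\phi_{ii}:=\phi'(\mu_i).
\]
In the eigenbasis of $H$, the derivative of $H\mapsto\phi(H)$ multiplies the $(i,j)$ entry by $\phi_{ij}$.

\begin{lemma}\label{mask}
\textup{(a)} For every bounded Lipschitz function $F$ of $H$, we have $\E[\partial_{\Psi\circ V}F]=\E[F\,\mathcal D(\phi)]$.

\textup{(b)} $\E\mathcal D(\phi)^2\le C\,\E\big[\sum_i\phi(\mu_i)^2+\sum_{i,j}\phi_{ij}^2\big]$.

\textup{(c)} There is an event $\Omega$ of probability $1-n^{-\infty}$, independent of the diagonal entries, on which $\|Z\|\le C\sqrt n$ and
\[
|f^\top(\Psi-J)f'|\le T^{-1/3}\quad\text{whenever}\quad\|f\|_1,\|f'\|_1\le1,\quad\|f\|_\infty,\|f'\|_\infty\le1/T.
\]
\end{lemma}

\begin{proof}
Condition on the set of active entries and on the values of the others. The active entries are then uniform on a box. The component $X_e=\psi_eV_e$ vanishes on the two faces orthogonal to the direction $e$, and $\mathcal D(\phi)=-\sum_e\partial_eX_e$. One integration by parts gives (a). Two give
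\[
\E\Big(\sum_e\partial_eX_e\Big)^2=\E\sum_{e,e'}\partial_{e'}X_e\,\partial_eX_{e'}\le\E\sum_{e,e'}(\partial_{e'}X_e)^2,
\]
with sums over active entries. This implies (b).

In (c), the bound on $Z$ is standard for independent, bounded, centered entries. The diagonal of $\Psi-J$ contributes at most $C/T$ to the bilinear form. For the off-diagonal part it suffices to consider extreme points $f,f'$, which have $T$ nonzero coordinates equal to $\pm1/T$. There are at most $(2n)^{2T}$ such pairs. By Hoeffding's inequality, each gives a value above $T^{-1/3}/2$ with probability at most $2\exp(-cT^{4/3})$.
\end{proof}

In the direction $\Psi\circ V$, the eigenvalue $\mu_i$ has velocity
\begin{equation}\label{vel}
\dot\mu_i=v_i^\top(\Psi\circ V)v_i=\phi(\mu_i)+\sum_l\phi(\mu_l)\,(v_i\circ v_l)^\top(\Psi-J)(v_i\circ v_l).
\end{equation}
Here $\|v_i\circ v_l\|_1\le1$ and $\|v_i\circ v_l\|_\infty\le\|v_i\|_\infty$. So each quadratic form is always $O(1)$, and on $\Omega$ it is at most $T^{-1/3}$ in absolute value if $\|v_i\|_\infty\le1/T$.

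\section{Proof of Theorem \ref{law}: shifting the spectrum}\label{sec:shift}

\begin{proposition}\label{shift}
Let $E$ be $K$-regular, $1\le R\le\log n$ and $y=R\eta$. For all $x$ and $0<r\le y$,
\[
\Big|\frac{\E N(I_r)}{2r}-\frac{\E N(I_y)}{2y}\Big|\le CR\sqrt{\frac n{\log n}}.
\]
\end{proposition}

\begin{proof}
We may take $x=0$. Put $Y=T^{1/7}\eta$ and $L=\log(Y/y)\ge c\log n$. Fix a smooth decreasing function $g$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\phi(t)=g(L^{-1}\log(|t|/y))$. Then $\phi=1$ on $I_y$ and $\phi=0$ outside $I_Y$.

\emph{The cost of the shift.} Let $U_0=I_y$, and let $U_l=\{2^{l-1}y<|t|\le2^ly\}$ for $l\ge1$. If $\mu_i\in U_l$ and $\mu_j\in U_{l'}$ with $l\le l'$, then
\[
|\phi_{ij}|\le\frac{C(1+l'-l)}{L\,2^{l'}y},
\]
and $\phi_{ij}=0$ if $l>2L$. Lemma \ref{meso} gives $\E N(U_l)N(U_{l'})\le Cn2^{l+l'}y^2$. By Lemma \ref{mask}(b),
\[
\E\mathcal D(\phi)^2\le CT^{1/7}+\frac{Cn}{L^2}\sum_{l\le2L}\sum_{l'\ge l}(1+l'-l)^22^{l-l'}\le\frac{Cn}{\log n}.
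\]

Let $f$ be the function supported on $I_y$ with $f'=\frac1{2r}\one_{I_r}-\frac1{2y}\one_{I_y}$. Then $|\Tr f(H)|\le N(I_y)$. Lemma \ref{mask}(a), Cauchy--Schwarz and Lemma \ref{meso} give
\begin{equation}\label{flux}
\Big|\frac1{2r}\E\sum_{\mu_i\in I_r}\dot\mu_i-\frac1{2y}\E\sum_{\mu_i\in I_y}\dot\mu_i\Big|\le CR\sqrt{\frac n{\log n}}.
\end{equation}

\emph{The velocities.} Let $t\in\{r,y\}$, and let $\mathcal B$ be the event that $\Omega$ fails or $N(I_Y)>T^{1/6}$. For each $a$, it is contained in the event that $\Omega$ fails or $N_a(I_Y)>T^{1/6}-1$. The latter is independent of $\xi_{aa}$ and has probability $n^{-\infty}$ by Lemma \ref{meso}. Hence, by \eqref{avg},
\[
\E[N(I_t)\one_{\mathcal B}]=\sum_a\E[\nu_a(I_t)\one_{\mathcal B}]\le n^{-\infty}t.
\]
For $\mu_i\in I_t$, formula \eqref{vel} bounds $|\dot\mu_i-1|$ by $Cn$ always, by $CT^{1/6}$ outside $\mathcal B$, and by $T^{-1/6}$ outside $\mathcal B\cup\mathcal S_1(t)$. By Lemma \ref{spiky}(a),
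\[
\frac1{2t}\E\sum_{\mu_i\in I_t}|\dot\mu_i-1|\le T^{-1/6}\,\frac{\E N(I_t)}{2t}+CT^{32}.
\]
Insert this in \eqref{flux}, and recall that $\E N(I_y)/y\le C\sqrt n$. We first obtain $\E N(I_r)/r\le CR\sqrt n$, and then the proposition.
\end{proof}

Take $R=1$ and split a longer interval into short ones. This proves
\begin{equation}\label{k1}
\E N(I)\le C\sqrt n\,|I|,
\end{equation}
the case of bounded $n$ being covered by Theorem \ref{wegner}. To identify the constant we use the following lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{local}
Let $E$ be $K$-regular and normalized. Fix a sequence $R\to\infty$ with $R\le\log n$. Uniformly in $A$ and $x$,
\[
\E\im\Tr G(x+\ii R\eta)=\pi\sqrt n\,\varrho_A(x/\sqrt n)+o(\sqrt n).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{law}]
Let $R=(\log n)^{1/4}$, $y=R\eta$ and $y'=\sqrt R\,\eta$. The convolution of $\one_{I_y}$ with the Poisson kernel of width $y'$ differs from $\one_{I_y}$ by $o(y)$ in $L^1$. By \eqref{k1}, Lemma \ref{local} and \eqref{biane},
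\[
\E N(I_y)=\frac1\pi\int_{I_y}\E\im\Tr G(t+\ii y')\,dt+o(y\sqrt n)=2y\sqrt n\,\big(\varrho_A(x/\sqrt n)+o(1)\big).
\]
By Proposition \ref{shift}, the same holds with any $r\le y$ in place of $y$. Split $D$ into such intervals and use \eqref{biane} once more.
\end{proof}

\section{Proof of Theorem \ref{rep}: dilating a cluster}\label{sec:dil}

\subsection{Two reductions}
For $k=1$, claim \eqref{star} follows from \eqref{k1} in the fixed case and is trivial in the integrated case. Let $k\ge2$, and assume it for $k-1$. We may take $n$ large. Indeed, \eqref{row} holds for any threshold $T$, and the choice $T=\sqrt n$ settles the case of bounded $n$.

We may also assume that the logarithm of each density is $n^2$-Lipschitz. To see this, put $\theta=n^{-2}$ and $\kappa(t)=e^{-|t|/\theta}/(2\theta)$. Since $\kappa-\theta^2\kappa''$ is the unit mass at zero and $|\kappa'|=\kappa/\theta$, a regular density satisfies
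\[
p=\kappa*p-\theta^2\kappa'*p'\le\bar p:=\min\big\{\kappa*(p+\theta|p'|),\ Ke^{-|t|/K}\big\}.
\]
Here $|p'|$ is the variation measure of $p$. The function $\bar p$ has variation at most $4K$, its integral lies in $[1,1+K\theta]$, and its logarithm is $n^2$-Lipschitz. Normalizing the functions $\bar p$ gives a $4K$-regular noise. The original joint density is at most $e^K$ times the new one, so it suffices to prove \eqref{star} for the new noise.

\subsection{Bounding the divergence}
Fix a center, which we write as $x=0$, and let $\eps\le1/8$. Let $s$ be the $k$th smallest of the numbers $|\mu_i|$, so that $N(I_r)\ge k$ means $s\le r$. Write $\Theta=\Theta(x,\eta)$ and $G=G(\ii\eta)$. Choose a smooth $\phi$ supported on $[-\eta,\eta]$, with
\[
\phi(t)=t\ \text{ for }|t|\le2r,\qquad|\phi|\le3r,\qquad\phi'\ge-C\eps.
\]
For $\eps\ge n^{-12}$ we use the mask of Section \ref{sec:tools}. For $\eps<n^{-12}$ we use $\Psi=J$ and $\zeta_e=-p_e'/p_e$ instead. Lemma \ref{mask}(a) remains valid, and now $\|Z\|\le n^3$.

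Let $\alpha$ be the maximum of $|f^\top(\Psi-J)f'|$ over vectors $f,f'$ of the form $v_i\circ v_l$ with $|\mu_i|\le2r$. We always have $\alpha\le C$. Outside $\Omega^c\cup\mathcal S_k(2r)$ we have $\alpha\le T^{-1/3}$, and $\alpha=0$ when $\Psi=J$.

\begin{lemma}\label{div}
On the event $s\le2r$, we have almost surely
\[
|\partial_{\Psi\circ V}s-s|\le C\alpha r\Theta,\qquad -\mathcal D(\phi)\ge d-C\big(\alpha+\eps\Theta^2+r\|Z\|\Theta\big).
\]
\end{lemma}

\begin{proof}
On this event $\Theta\ge1$, and the set $\mathcal N=\{i:|\mu_i|\le2\eta\}$ has at most $5\Theta$ elements. The first claim follows from \eqref{vel}. Also $|\Tr(ZV)|\le Cr\|Z\|\Theta$. The formula for the derivative of $\phi(H)$ gives
\[
\sum_e\psi_e\partial_eV_e=\sum_{i,j}\phi_{ij}w_{ij},\qquad
w_{ij}:=\frac14\sum_{a,b}\psi_{ab}\big(v_i(a)v_j(b)+v_i(b)v_j(a)\big)^2\in[0,C].
\]
We split this sum into three parts.

If $i,j$ both belong to the $k$ eigenvalues nearest zero, then $\phi_{ij}=1$ and $|w_{ij}-\frac12(1+\one_{i=j})|\le\alpha$. These pairs contribute at least $d-k^2\alpha$.

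The other pairs in $\mathcal N\times\mathcal N$ have $\phi_{ij}\ge-C\eps$. They contribute at least $-C\eps\Theta^2$.

The remaining pairs contribute $2\sum_{|\mu_i|\le\eta}\phi(\mu_i)\sum_{j\notin\mathcal N}w_{ij}/(\mu_i-\mu_j)$. Up to an error $O(\Theta/\eta)$, the inner sum is
\[
-\sum_j\frac{w_{ij}}{\mu_j-\ii\eta}=-\frac12\sum_{a,b}\psi_{ab}\big(v_i(a)^2G_{bb}+v_i(a)v_i(b)G_{ab}\big).
\]
Its modulus is at most $C\sum_b|G_{bb}|+C\|G\|_\HS\le C\Theta/\eta$. So these pairs contribute $O(\eps\Theta^2)$.
\end{proof}

\subsection{Passing from one scale to the next}
Let $\chi(t):=\big(\max\{t,r\}^{-d}-(2r)^{-d}\big)_+$. Then $\chi\ge0$, and for almost every $t>0$,
\[
t\chi'(t)+d\chi(t)=d\,r^{-d}\one_{t\le r}-d\,(2r)^{-d}\one_{t\le2r}.
\]
Apply Lemma \ref{mask}(a) to $F=\chi(s)$, and insert Lemma \ref{div}. With $u(\eps):=\eps^{-d}\,\P^*(s\le\eps\eta)$, we get
\begin{equation}\label{rec}
u(\eps)\le u(2\eps)+C\eps^{-d}\,\E^*\big[\one_{s\le2r}(\alpha\Theta+\eps\Theta^2+r\|Z\|\Theta)\big].
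\end{equation}

If $\eps\ge n^{-12}$, the complement of $\Omega$ contributes $n^{-\infty}$ to the expectation. This holds in the integrated case too, because $\Theta\le n$ and the centers with $s\le2r$ have measure at most $4rn$. Apart from that event, $\eps\Theta^2+r\|Z\|\Theta\le C\eps^{3/4}\Theta^2$ in both ranges of $\eps$. Splitting at $\Theta=\eps^{-1/8}$ and using \eqref{mom}, we find
\[
\eps^{3/4}\,\E^*[\one_{s\le2r}\Theta^2]\le\eps^{1/2}\,\P^*(s\le2r)+C\eps^{d+1}.
\]
The term with $\alpha$ occurs only for $\eps\ge n^{-12}$. Splitting at $\Theta=T^{1/6}$ and using Lemma \ref{spiky}(b),
\[
\E^*[\one_{s\le2r}\alpha\Theta]\le T^{-1/6}\,\P^*(s\le2r)+CT^{1/6}n^{-1/4}\eps^d+n^{-\infty}.
\]
Therefore \eqref{rec} becomes
\[
1+u(\eps)\le\big(1+C\eps^{1/2}+CT^{-1/6}\one_{\eps\ge n^{-12}}\big)\big(1+u(2\eps)\big).
\]
The product of these factors over all dyadic $\eps\le1/8$ is bounded, and $u(1/4)\le C$. This proves \eqref{star} for dyadic $\eps$, and by monotonicity for all $\eps\le1$.

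\begin{proof}[Proof of Theorem \ref{rep}]
For $\eps\le1$ we have $N(I_r)\le2\Theta$. Use \eqref{star} for $k$ and $k+1$, and use \eqref{mom} on the event $N(I_r)>\max\{k,1/\eps\}$. This gives
\begin{equation}\label{final}
\E^*\big[N(I_r)\one_{N(I_r)\ge k}\big]\le k\,\P^*(N(I_r)\ge k)+\eps^{-1}\P^*(N(I_r)\ge k+1)+C\eps^d\le C\eps^d.
\end{equation}
The fixed case is \eqref{repA} for short intervals. For long intervals, \eqref{repA} follows from \eqref{k1}.

Claim \eqref{repB} is trivial for $\eps>1$. If $\tilde\lambda_i-\tilde\lambda_{i+k-1}\le r$, then $I_r$ contains these $k$ eigenvalues for a set of centers of measure at least $r$. So the left side of \eqref{repB} is at most $1/(r\eta)=n/\eps$ times the integrated case of \eqref{final}.
\end{proof}

\section{Concluding remarks}\label{sec:rem}

\subsection{Other noise models}
Since $A$ is arbitrary, Theorem \ref{rep} holds for any noise that becomes a translate of $K$-regular noise after conditioning. One example is regular noise plus any independent symmetric matrix. Another is noise with Cauchy entries, where we condition on their integer parts.

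\subsection{Bounded variation}
Theorem \ref{law} and \eqref{k1} use bounded variation only to bound each density from below on some interval. We do not know whether they hold under the sole assumption $p(t)\le Ke^{-|t|/K}$. We have also not determined the best constants in Theorem \ref{rep} for $k\ge2$.

\appendix
\section{Proof of Lemma \ref{local}}\label{app}

We derive an approximate form of \eqref{pastur} by a cumulant expansion, as in \cite{HKR}. The point is to make every bound independent of $A$. Fix $\tau\in(0,1)$. Constants in Step 2 may depend on $\tau$.

\emph{Step 1: stability of the equation.} Let $S(w)=\int(t-w)^{-1}d\mu_A(t)$ and $j(w)=\int|t-w|^{-2}d\mu_A(t)=\im S(w)/\im w$. Expand $\int|(t-\bar w)^{-1}-(t-w')^{-1}|^2d\mu_A$ and apply Jensen's inequality to the imaginary part. This gives
\begin{equation}\label{stab}
2\re\int\frac{d\mu_A(t)}{(t-w)(t-w')}\le j(w)+j(w')-\big(\im S(w)+\im S(w')\big)^2.
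\end{equation}
Take $m=m_A(\zeta)$ and $w=\zeta+m$. Then $j(w)<1$, so $|m|\le1$. The choice $w'=w$ gives $|1-S'(w)|\ge2(\im m)^2$. Since $dm/d\zeta=S'(w)/(1-S'(w))$, the function $(\im m_A)^3$ is $\frac32$-Lipschitz. This also proves \eqref{biane}.

For $\im m'>0$, put $w'=\zeta+m'$ and $\Delta=m'-S(w')$. We claim that
\begin{equation}\label{stab2}
\im w'\ge\tau\ \text{ and }\ |\Delta|\le\tau^3/16\quad\Longrightarrow\quad|m'-m|\le\tau.
\end{equation}
Let $\Gamma$ be the integral in \eqref{stab}, and put $b=\im S(w')\le\im w'+|\Delta|$. Then
\[
2(1-\re\Gamma)\ge1-b/\im w'+b^2\ge\tau^2/8,
\]
as one sees by separating the cases $b\le\frac12\im w'$ and $b>\frac12\im w'$. Since $(m'-m)(1-\Gamma)=\Delta$, the claim follows.

\emph{Step 2: the equation holds approximately.} Let $z=x+\ii y$, where $y=R\eta$ and $R$ is any sufficiently large number. Put
\[
\omega=\Tr G(z),\qquad\zeta=\eta z,\qquad m'=\eta\omega,\qquad M=(A-z-\omega)^{-1}.
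\]
The resolvent identity gives $\sqrt n\,\Delta=\omega-\Tr M=-\Tr((E+\omega)GM)$. Choose a smooth $\chi:\mathbb R\to[0,1]$, equal to $0$ below $\tau/2$ and to $1$ above $\tau$. Define the matrix
\[
U:=\chi(\im w')\,\frac{\bar\Delta}{\sqrt{1+|\Delta|^2}}\,M.
\]
It is a smooth function of $\omega$ alone. Its derivatives of order $l\le2$ in $\omega,\bar\omega$ have norm at most $C\eta^{l+1}$. We will show that
\begin{equation}\label{cum}
\sqrt n\;\E\Big[\chi(\im w')\frac{|\Delta|^2}{\sqrt{1+|\Delta|^2}}\Big]=-\E\Tr((E+\omega)GU)\le C\sqrt{n/R}.
\end{equation}

Lemma \ref{meso} gives $\E\|G\|_\HS^2\le Cn/R$. By Cauchy--Schwarz, the diagonal of $E$ therefore contributes $O(\sqrt{n/R})$. For $a\ne b$ and $F=(GU)_{ba}$, Taylor's formula gives
\[
\E[\xi_{ab}F]=\E[\partial_{ab}F]+O\big(\E\sup\nolimits_{\xi_{ab}\in\mathbb R}|\partial_{ab}^2F|\big).
\]
We have $\partial_{ab}\omega=-2(G^2)_{ab}$ and
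\[
\partial_{ab}F=-G_{bb}(GU)_{aa}-G_{ba}(GU)_{ba}+(G\,\partial_{ab}U)_{ba}.
\]
Summing over $a\ne b$ gives $-\omega\Tr(GU)$, with an error of at most
\[
C\eta\|G\|_\HS^2+C\eta^2\|G^2\|_\HS\|G\|_\HS\le C\eta\|G\|_\HS^2.
\]
The main term cancels the term with $\omega$ in \eqref{cum}. The error has expectation $O(\sqrt n/R)$.

It remains to bound the second derivatives. Let $B$ be the resolvent of $H$ with rows and columns $a,b$ removed. Let $X$ consist of columns $a,b$ of $H$ without those two rows. By the Schur complement formula, the $2\times2$ block of $G$ indexed by $a,b$ has norm at most
\[
\gamma:=\big(y+\lambda_{\min}(X^\top(\im B)X)\big)^{-1},
\]
and $\gamma$ does not depend on $\xi_{ab}$. Hence $\|Ge_a\|^2,\|Ge_b\|^2\le\gamma/y$. For $l=1,2$ it follows that $|\partial_{ab}^l\omega|\le C\gamma^l/y$ and $\|\partial_{ab}^lU\|\le C\eta\gamma^l$. Thus
\[
|\partial_{ab}^2F|\le C\eta\,\gamma^{5/2}y^{-1/2}.
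\]
By \eqref{inter}, $U$ vanishes for all values of $\xi_{ab}$ unless $y+\im\Tr B\ge\tau\sqrt n/4$. In that case, either $y\ge\tau\sqrt n/8$, or Lemma \ref{neg} applies to $y\im B$, whose trace is at least $\tau R/8$. Either way $\E[\gamma^3\mid B]\le C\eta^3$. So the $n^2$ remainders add up to $O(n^2\eta^3R^{-1/2})$, which proves \eqref{cum}.

By Markov's inequality and \eqref{stab2}, with probability at least $1-CR^{-1/2}$,
\begin{equation}\label{dich}
y+\im\Tr G(z)\ge\tau\sqrt n\quad\Longrightarrow\quad|\eta\Tr G(z)-m_A(\eta z)|\le\tau.
\end{equation}

\emph{Step 3: conclusion.} Now let $R$ be as in the lemma, and put $z_l=x+\ii2^lR\eta$. With probability $1-o(1)$, the implication \eqref{dich} holds at every $z_l$, $l\ge0$. Let $l$ be the first index at which its hypothesis holds.

If $l=0$, we have its conclusion at $z_0$. Otherwise $\eta\im\Tr G(z_0)\le\tau$. Doubling $y$ at most doubles $y+\im\Tr G$, so this quantity is at most $2\tau\sqrt n$ at $z_l$. Hence $\im m_A(\eta z_l)\le3\tau$ and $\eta|z_l-z_0|\le2\tau$. By Step 1, $\im m_A(\eta z_0)\le4\tau^{1/3}$.

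In both cases,
\[
|\eta\im\Tr G(z_0)-\pi\varrho_A(\eta x)|\le4\tau^{1/3}+o(1).
\]
The left side is bounded in $L^2$ by Lemma \ref{meso}, and $\tau$ is arbitrary. This proves the lemma. \qed

\end{document}
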